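# The exponent of a polyhedral Voronoi diagram

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every polyhedral distance function in every fixed dimension, we determine the worst-case complexity of the Voronoi diagram of $n$ generic points, up to a polylogarithmic factor. The exponent is an integer read off from the faces of the polar of the unit ball. We also prove a bound of $O(n^{d-1})$ with no logarithmic factor, and show that it is attained in every dimension $d\ge2$. For the $\ell_1$ metric, the complexity in $\mathbb R^4$ is $\Theta(n^3)$, and the exponent in $\mathbb R^d$ is $d-(2+o(1))\,d/\log_2 d$. Thus the bound $O(n^{\lceil d/2\rceil})$, which holds for $\ell_2$ and $\ell_\infty$, fails for $\ell_1$.

## 1. Introduction

Fix $d\ge2$ and a convex polytope $P\subset\mathbb R^d$ with $0$ in its interior. Let $Q$ be its polar, $A$ the vertex set of $Q$, and $m=|A|$ the number of facets of $P$. The distance function with unit ball $P$ is
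$$\|x\|=\max_{a\in A}\langle a,x\rangle .$$
It need not be symmetric. Let $V_P(n)$ be the largest number of faces in the Voronoi diagram of at most $n$ point sites in general position; Section 2 gives the definitions. Implied constants may depend on $P$.

### Previous results

The Euclidean Voronoi diagram has worst-case complexity $\Theta(n^{\lceil d/2\rceil})$ [12]. Boissonnat, Sharir, Tagansky and Yvinec [4] proved the same bound for $\ell_\infty$ and for simplicial distance functions. They proved $\Theta(n^2)$ for $\ell_1$ in $\mathbb R^3$, and showed that general position is essential. For arbitrary $P$, the answer is $\Theta(n)$ in the plane [6] and $\Theta(n^2)$ in $\mathbb R^3$, by Icking and Ma [11].

All these exponents equal $\lceil d/2\rceil$. For $d\ge4$ the general problem has remained open, including the case of $\ell_1$. To my knowledge, no lower bound with a larger exponent was known for any fixed $P$. The general upper bounds have exponent $d$: lower envelopes give $O(n^d\alpha(n))$ for piecewise linear functions [8] and $O(n^{d+\varepsilon})$ for algebraic ones [15]. See [7] for the tropical norm and [14] for a recent summary.

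Larger lower bounds are known in other settings: when the sites are flats [2] or lines [10], and for a non-polytopal unit ball in $\mathbb R^3$ [3].

### New results

**Definition.** A *ladder* is a sequence $G_1,\dots,G_t$ of proper faces of $Q$ such that, for each $i$, some affine function $u_i$ vanishes on $G_1\cup\dots\cup G_{i-1}$ and takes both positive and negative values on $G_i$. Let $\tau(P)$ be the greatest length of a ladder.

**Theorem 1.** For every $P$,
$$V_P(n)=\Omega\big(n^{\tau(P)}\big)\qquad\text{and}\qquad V_P(n)=O\big(n^{\tau(P)}\log^{m(d+1)}n\big).$$

**Theorem 2.** For every $P$, we have $\lceil d/2\rceil\le\tau(P)\le d-1$ and $V_P(n)=O(n^{d-1})$. For each $d\ge 2$, some centrally symmetric $P$ has $V_P(n)=\Theta(n^{d-1})$.

**Theorem 3.** Let $\tau_d$ be the exponent $\tau(P)$ for the $\ell_1$ metric in $\mathbb R^d$. As $d\to\infty$,
$$\tau_d=d-(2+o(1))\frac{d}{\log_2 d}.$$
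Moreover, $\tau_d\ge\lfloor(2d+1)/3\rfloor$ for all $d\ge2$, and $\tau_4=\tau_5=3$.

Consequently the $\ell_1$ diagram in $\mathbb R^4$ has worst-case complexity $\Theta(n^3)$, and $\tau_d>\lceil d/2\rceil$ exactly when $d=4$ or $d\ge6$.

**Example.** The cubic behaviour in $\mathbb R^4$ can be checked by hand. Let $M=10N^2$ and take the $3N$ sites
$$(4i,M,M,M),\quad (M,4j,-M,-M),\quad (M,2M,5Nk,-5Nk),\qquad 1\le i,j,k\le N.$$
The point $(4i,\,4j,\,5Nk+2i,\,-5Nk-2j)$ has $\ell_1$ distance $3M-2i-2j$ from the three displayed sites and is farther from all the others. So $N^3$ triples define Voronoi faces. Section 3 gives such configurations in general position.

### Method

A related structure appears in the work of Alonso, Kerber, Lam, Lesnick and Rathod [1] on Delaunay complexes of the sublevel sets of a *bifunction* $\gamma\colon X\to\mathbb R^2$. They treat the two parameters as additional geometric coordinates. They show that the sites in conflict with a fixed simplex form an antichain under $\gamma$, that is, a staircase, and that these staircases generate their complex [1, Section 4].

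Staircases also arise in our setting. A polyhedral ball cuts out a sublevel set of a function $X\to\mathbb R^m$, so every pair of facets defines a bifunction. For the lower bound, we superimpose staircases at separated scales, each resembling the interlevel bifunction $(-\delta,\delta)$ of [1]. For the upper bound, we show that if many sites can complete a fixed tuple, then they contain a long staircase. Comparing the scales of these staircases produces a ladder. No theorem of [1] is needed in the proofs.

## 2. Preliminaries

### Balls as sublevel sets

Write $\hat a=(a,1)\in\mathbb R^{d+1}$, and let $\operatorname{lin}S=\operatorname{span}\{\hat a:a\in S\}$ for $S\subset\mathbb R^d$. We identify affine functions on $\mathbb R^d$ with linear functionals on $\mathbb R^{d+1}$.

Identify a site $x$ with the function $x(a)=\langle a,x\rangle$. Identify the ball $c+rP$ with the affine function $f(a)=\langle a,c\rangle+r$, so that its radius is $f(0)$. Then
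$$x\text{ lies in the ball }f\iff x(a)\le f(a)\text{ for all }a\in A .$$
Thus the sites in a ball form a sublevel set of $\gamma(x)=(x(a))_{a\in A}$.

### General position

A finite set $X$ is *generic* if, for every affine $f$ with $f(0)>0$, the subspaces
$$T_x(f)=\operatorname{lin}\{a\in A:x(a)=f(a)\},\qquad x\in X,$$
form a direct sum.

This can fail only on finitely many hyperplanes in the space of configurations. Indeed, a failure gives a nontrivial relation $\sum_x(v_x,h_x)=0$ with $(v_x,h_x)\in T_x(f)$. The relation can be chosen from a finite list depending only on $Q$ and $|X|$. We have $\langle v_x,x\rangle=\langle v_x,c\rangle+h_xr$, so $v_x=0$ forces $h_x=0$. Summing gives $\sum_x\langle v_x,x\rangle=0$, a linear equation that involves every site occurring in the relation.

Hence generic sets are dense. Also, when sites are added to a generic set, genericity can be restored by perturbing only the new sites.

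### Complexity

The *label* of $c\in\mathbb R^d$ is
$$\Lambda(c)=\Big\{(x,a)\in X\times A:\ \langle a,x-c\rangle=\|x-c\|=\min_{y\in X}\|y-c\|\Big\}.$$
If $(x,a)\in\Lambda(c)$, we call $a$ a *contact* of $x$. The contacts of a nearest site are the vertices of a face of $Q$.

The *faces* of the Voronoi diagram are the connected components of the sets of constant label. A point is a *vertex* if the vectors $\hat a$ of its contacts span $\mathbb R^{d+1}$. A *Delaunay set* is the set of nearest sites of some point. The next lemma shows that it does not matter which of these we count.

**Lemma 4.** For generic $X$, Delaunay sets have at most $d+1$ elements. The numbers of faces, vertices and Delaunay sets agree up to constant factors.

*Proof.* The first claim follows from genericity. Hence labels have bounded size, and each Delaunay set supports $O(1)$ labels. A vertex is determined by its label, and there are at least as many faces as Delaunay sets. It remains to bound faces by vertices.

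For $c'$ near $c$, the label $\Lambda(c')$ is determined by the order of the numbers $\langle a,x-c'\rangle$ with $(x,a)\in\Lambda(c)$. So $c$ lies in the closure of $O(1)$ faces. If $c$ is not a vertex, these numbers all change equally along some line through $c$. In that case $c$ is interior to a segment in each of those closures.

The closure of a face lies in a pointed cone $\{c:\langle a,x-c\rangle=\|x-c\|\}$. It therefore has a point that is not interior to any segment it contains. That point is a vertex. ∎

### Elementary facts on ladders

Say that a face $G$ can be *crossed over* a subspace $W\subset\mathbb R^{d+1}$ if some functional vanishing on $W$ takes both signs on $G$. Each of the following conditions is sufficient.

* **(C1)** $\dim(W+\operatorname{lin}G)\ge\dim W+2$. Two vertices of $G$ are then independent modulo $W$, and we can assign them the values $\pm1$.
* **(C2)** $\operatorname{lin}G\not\subset W$, and $\hat p\in W$ for some $p$ in the relative interior of $G$. Any functional vanishing on $W$ but not on $G$ then works.

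For a ladder, put $W_i=\operatorname{lin}(G_1\cup\dots\cup G_i)$ and $W_0=0$.

**Lemma 5.** Each step of a ladder increases $\dim W_i$, and each of the first two steps increases it by at least $2$. Moreover, $\lceil d/2\rceil\le\tau(P)\le d-1$.

*Proof.* The functional $u_i$ vanishes on $W_{i-1}$ but not on $W_i$, and $G_1$ has at least two vertices.

For the second step, choose vertices $\alpha,\beta$ of $G_2$ with $u_2(\alpha)>0>u_2(\beta)$. Let $h\ge0$ on $Q$ be an affine function whose zero set in $Q$ is $G_1$. Then $h(\alpha),h(\beta)>0$. Since $h$ and $u_2$ both vanish on $W_1$, the vectors $\hat\alpha,\hat\beta$ are independent modulo $W_1$. This gives $\tau(P)\le d-1$.

For the lower bound, suppose $\dim W\le d-1$ and choose a vertex $v$ with $\hat v\notin W$. The lifts of $v$ and its neighbours span $\mathbb R^{d+1}$, so some edge at $v$ increases the dimension by exactly $2$. Applying (C1) repeatedly gives a ladder of length $\lfloor(d+1)/2\rfloor=\lceil d/2\rceil$. ∎

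## 3. The lower bound in Theorem 1

Each new family of sites will cut a thin bundle of Voronoi faces created by the earlier families. Cutting thin tunnels is also the mechanism of the three-dimensional construction in [3].

Let $G_1,\dots,G_t$ be a ladder, with $|u_i|\le1$ on $Q$. Choose $\mu>0$ such that every $u_i$ takes a value $\ge\mu$ and a value $\le-\mu$ on $G_i$.

Since $G_i$ is a proper face, there is $p_i\in\mathbb R^d$ with $\langle a,p_i\rangle=1$ on $G_i$ and $\langle a,p_i\rangle<1$ on $A\setminus G_i$. There is also $q_i$ with $\langle a,q_i\rangle=u_i(a)$ on $G_i$: add $u_i(0)p_i$ to the gradient of $u_i$.

Fix $N$. Choose $\eta_1,\dots,\eta_t>0$ and put $\delta_i=4\eta_i/\mu$, in such a way that
$$(N+1)\sum_{l<i}\delta_l<\eta_i/2\quad\text{for all }i.$$
Take the $tN$ sites
$$x_{i,s}=(1-\eta_i)p_i+s\delta_iq_i,\qquad 1\le i\le t,\quad 1\le s\le N.$$
Perturb them to a generic set, changing the values of $x_{i,s}$ on $Q$ by less than $\eta_i/2$. Consider the balls
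$$f_w=1+\sum_l w_lu_l,\qquad 0\le w_l\le(N+1)\delta_l .$$
All the $\eta_i$ may be scaled down by a common factor. We may therefore assume that $f_w(0)>0$, and that $f_w(a)>x_{i,s}(a)$ whenever $a\in A\setminus G_i$.

For $l>i$, the function $u_l$ vanishes on $G_i$. So on $G_i$ we have
$$f_w-x_{i,s}=\eta_i+(w_i-s\delta_i)u_i+e,\qquad |e|<\eta_i,$$
where the function $e$ does not depend on $w_i,\dots,w_t$. It follows that:

* $x_{i,s}$ is interior to the ball if $w_i=s\delta_i$;
* $x_{i,s}$ is outside the ball if $|w_i-s\delta_i|\ge\delta_i/2$;
* whether $x_{i,s}$ is inside, on or outside the boundary does not depend on $w_{i+1},\dots,w_t$.

Given $(s_1,\dots,s_t)\in\{1,\dots,N\}^t$, choose $w_1,\dots,w_t$ in turn. By continuity, some $w_i\in(s_i\delta_i,(s_i+\frac12)\delta_i)$ puts $x_{i,s_i}$ on the boundary. All other sites of family $i$ are then outside. Thus $\{x_{1,s_1},\dots,x_{t,s_t}\}$ is a Delaunay set, and there are $N^t$ such sets. ∎

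## 4. The upper bound in Theorem 1

By Lemma 4, it suffices to prove the following statement for $k\le d+1$. It needs no general position.

**Theorem 6.** Fix $k\ge1$. For any set $X$ of $n$ points, the number of $k$-element sets of the form $X\cap(c+rP)$ is $O(n^{\tau(P)}\log^{km}n)$.

For each such set, fix an ordering $x_1,\dots,x_k$ and a ball $f$ that cuts it out. Call $(x_1,\dots,x_k;f)$ a *record*.

### 4.1 Types

We use canonical intervals, as in range trees. For $a\in A$, let $v_1<\dots<v_j$ be the distinct values $x(a)$ with $x\in X$. Choose $v_{j+1}$ larger than these values and larger than $f(a)$ for every record. Build a balanced binary tree whose leaves are the intervals $[v_i,v_{i+1})$, in order. Identify each node with the union of its leaves.

For a site $x$ in the ball $f$ of a record, let $J(x,f,a)$ be the smallest node containing both $x(a)$ and $f(a)$. Then
$$x(a)\le f(a)<x'(a)\le f'(a)\ \Longrightarrow\ J(x,f,a)\ne J(x',f',a).\tag{1}$$
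Indeed, a common node cannot be a leaf, because a leaf contains only one site value. If it were internal, $f(a)$ would lie in its right child and $x'(a)$ in its left child, contradicting $f(a)<x'(a)$.

For a record, write $J_{i,a}=J(x_i,f,a)$. Its *type* consists of:

* the depths of the $km$ nodes $J_{i,a}$;
* a linear order $\prec$ on the pairs $(i,a)$ along which the Euclidean lengths $|J_{i,a}|$ are nondecreasing, with ties broken by a fixed rule.

There are $O(\log^{km}n)$ types. Fix one, and let $\mathcal R$ be its set of records.

Let $I\subset\{1,\dots,k\}$. Call $i\in I$ *rich in $I$* if there are $K$ records in $\mathcal R$ that have the same sites in the positions $I\setminus\{i\}$ and pairwise different sites in position $i$.

**Proposition 7.** There is $K=K(P,k)$ such that, if every $i\in I$ is rich in $I$, then $|I|\le\tau(P)$.

This implies Theorem 6. Let $\mathcal R_I$ be the set of tuples $(x_i)_{i\in I}$ arising from $\mathcal R$. If $|I|>\tau(P)$, some $i$ is not rich in $I$, and so $|\mathcal R_I|\le K|\mathcal R_{I\setminus\{i\}}|$. Iterating gives $|\mathcal R|\le K^kn^{\tau(P)}$.

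We now prove the proposition. Since $\tau(P)\ge1$, we may assume $|I|\ge2$.

### 4.2 Rich positions give staircases

Let $L$ be a large constant, to be chosen in terms of $P$.

**Lemma 8.** If $K$ is large enough, then for each $i\in I$ there are distinct $\alpha_i,\beta_i\in A$ with $(i,\alpha_i)\prec(i,\beta_i)$, and records in $\mathcal R$ indexed by $s=0,\dots,L+1$, with the following properties. The records agree in the positions $I\setminus\{i\}$. Their $i$-th sites $x^s$ and their balls $f^s$ satisfy
$$f^s(\alpha_i)<x^{s'}(\alpha_i)\quad\text{and}\quad f^{s'}(\beta_i)<x^s(\beta_i)\qquad\text{for } s<s'.\tag{2}$$
Finally, with $g^s=f^s-x^s$, either $g^s(\beta_i)\ge g^s(\alpha_i)$ for all $s$, or $g^s(\alpha_i)\ge g^s(\beta_i)$ for all $s$.

*Proof.* Start with $K$ records witnessing richness. Join two of them if the ball of one contains the $i$-th site of the other. Each ball contains $k$ sites, so this graph has average degree at most $2k$. It has an independent set of size at least $K/(2k+1)$, which we order arbitrarily.

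Colour a pair $s<s'$ by a pair $(\alpha,\beta)\in A^2$ with $f^s(\alpha)<x^{s'}(\alpha)$ and $f^{s'}(\beta)<x^s(\beta)$. Ramsey's theorem gives a monochromatic set of $2L+4$ records. At least half of them satisfy the same inequality between $g^s(\alpha)$ and $g^s(\beta)$.

Since $x^s\le f^s$ on $A$, the values $f^s(\alpha)$ strictly increase and the values $f^s(\beta)$ strictly decrease. Hence $\alpha\ne\beta$. Reversing the sequence exchanges the roles of $\alpha$ and $\beta$, so we can arrange $(i,\alpha)\prec(i,\beta)$. ∎

Thus the sites $x^s$ form a staircase for the bifunction $x\mapsto(x(\alpha_i),x(\beta_i))$. Fix one staircase for each $i\in I$. Different staircases need not share any record; they are related only through the common type.

### 4.3 Comparing scales

Let $G_i$ be the smallest face of $Q$ containing $\alpha_i$ and $\beta_i$; it may be $Q$ itself. The midpoint of $\alpha_i\beta_i$ lies in the relative interior of $G_i$.

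A nonnegative affine function on a polytope is bounded by a constant times its value at a fixed relative interior point. So there is $C=C(P)\ge2$ such that every affine $g\ge0$ on $Q$ satisfies
$$\max_{G_i}g\le C\max\{g(\alpha_i),g(\beta_i)\},\qquad \max_Qg\le Cg(0).\tag{3}$$

For $i\in I$ and $b\in\{\alpha_i,\beta_i\}$, let $S_i(b)\subset A$ consist of:

* the vertex $\alpha_l$, for each $l\in I\setminus\{i\}$ with $(l,\alpha_l)\prec(i,b)$;
* all vertices of $G_l$, for each $l\in I\setminus\{i\}$ with $(l,\beta_l)\prec(i,b)$.

Put $Z_i(b)=\operatorname{lin}S_i(b)$.

**Lemma 9.** If $L$ is large enough, the following hold for every $i\in I$.

(a) $\hat\alpha_i\notin Z_i(\alpha_i)$.

(b) If $\hat\beta_i\in Z_i(\beta_i)+\mathbb R\hat\alpha_i$, then $\hat\alpha_i\notin Z_i(\beta_i)$, and $\hat\beta_i\in\kappa\hat\alpha_i+Z_i(\beta_i)$ for some $\kappa<0$. Moreover, in this case $G_i\ne Q$.

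*Proof.* Work with the staircase of $i$, and put $u=f^L-f^1$. Then $u(\alpha_i)>0>u(\beta_i)$.

*Step 1: $u$ is small on $S_i(b)$.* For $l\in I\setminus\{i\}$, the site $x_l$ is the same in all records of this staircase. So is the node $J_{l,a}$, because it is the node of a prescribed depth containing $x_l(a)$. Let $\lambda_{l,a}$ be its length. Then
$$0\le(f^s-x_l)(a)\le\lambda_{l,a}\quad\text{for all }s\text{ and }a.$$
Hence $|u(\alpha_l)|\le\lambda_{l,\alpha_l}$. Since $\lambda_{l,\alpha_l}\le\lambda_{l,\beta_l}$, inequality (3) also gives $|u|\le C\lambda_{l,\beta_l}$ on $G_l$.

Let $b\in\{\alpha_i,\beta_i\}$. The nodes $J(x^s,f^s,b)$ have equal depth, and they are distinct by (1) and (2). They are therefore disjoint. They contain the monotone values $f^s(b)$, so those with $1<s<L$ lie between $f^1(b)$ and $f^L(b)$. If $(l,a)\prec(i,b)$, each of them has length at least $\lambda_{l,a}$, and so $|u(b)|\ge(L-2)\lambda_{l,a}$. Therefore
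$$|u(a)|\le\frac{C}{L-2}\,|u(b)|\qquad\text{for all }a\in S_i(b).\tag{4}$$

*Step 2: linear relations.* Since $A$ is finite, there is $M=M(P)\ge1$ with the following property. Whenever $a\in A$, $S\subset A$ and $\hat a\in\operatorname{lin}S$, there is a representation of $\hat a$ whose nonzero coefficients have absolute values in $[1/M,M]$. Take $L$ so large that $mMC/(L-2)\le1/2$.

If $\hat b\in Z_i(b)$, then (4) gives $|u(b)|\le|u(b)|/2$, which is impossible. This proves (a), and also shows that $\hat\beta_i\notin Z_i(\beta_i)$.

Now assume the hypothesis of (b). Then $\hat\alpha_i\notin Z_i(\beta_i)$, and $\hat\beta_i\in\kappa\hat\alpha_i+Z_i(\beta_i)$ with $1/M\le|\kappa|\le M$. By (4),
$$|u(\beta_i)-\kappa u(\alpha_i)|\le|u(\beta_i)|/2.$$
Hence $\kappa<0$ and
$$\frac1{2M}\le\frac{u(\alpha_i)}{|u(\beta_i)|}\le2M.\tag{5}$$

*Step 3: $G_i$ is proper.* Suppose $G_i=Q$. Choose $l\in I\setminus\{i\}$, and put
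$$y_s=(f^s-x_l)(\alpha_i),\qquad z_s=(f^s-x_l)(\beta_i).$$
Both sequences are nonnegative, $y_s$ increases, and $z_s$ decreases.

Suppose first that $g^s(\beta_i)\ge g^s(\alpha_i)$ for all $s$. Sites vanish at $0$. So for $s\le L$, inequalities (3) and (2) give
$$\max\{y_s,z_s\}\le Cf^s(0)=Cg^s(0)\le C^2g^s(\beta_i)\le C^2(z_s-z_{s+1}).$$
With $\theta=1-C^{-2}$, we obtain $z_{s+1}\le\theta z_s$, and then
$$u(\alpha_i)\le y_L\le C^2z_L\le C^2\theta^{L-1}z_1\le C^4\theta^{L-1}(z_1-z_2)\le C^4\theta^{L-1}|u(\beta_i)|.$$
In the other case, the same argument applied to the reversed sequence gives $|u(\beta_i)|\le C^4\theta^{L-1}u(\alpha_i)$. For large $L$, both conclusions contradict (5). ∎

### 4.4 Extracting a ladder

Call the $2|I|$ pairs $(i,\alpha_i)$ and $(i,\beta_i)$ *events*, and order them by $\prec$. The event $(i,\alpha_i)$ contributes the vector $\hat\alpha_i$, and the event $(i,\beta_i)$ contributes the space $\operatorname{lin}G_i$. Let $U(e)$ be the span of the contributions strictly before $e$. Then
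$$U(i,\alpha_i)=Z_i(\alpha_i),\qquad U(i,\beta_i)=Z_i(\beta_i)+\mathbb R\hat\alpha_i .$$

Call $i$ *tight* if $\operatorname{lin}G_i\subset U(i,\beta_i)$, and *loose* otherwise. The lifts of $\alpha_i$ and its neighbours in $G_i$ span $\operatorname{lin}G_i$. So for loose $i$ there is an edge $E_i=[\alpha_i,\beta_i']$ of $G_i$ with $\hat\beta_i'\notin U(i,\beta_i)$.

Attach the vector $\hat\alpha_i$ to the event $(i,\alpha_i)$, for every $i$. Attach $\hat\beta'_i$ to $(i,\beta_i)$, for loose $i$. By Lemma 9(a) and the choice of $\beta_i'$, a vector attached to $e$ lies outside $U(e)$. It lies in $U(e')$ for every later event $e'$. Hence:

> $(*)$ For each event $e$, the vectors attached to $e$ and to later events are linearly independent modulo $U(e)$.

List first the edges $E_i$ for loose $i$, in any order. Then list the faces $G_i$ for tight $i$, in the order of the events $(i,\beta_i)$. We claim that this is a ladder.

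The edges are proper faces, since $d\ge2$. The lifts of all their endpoints are independent by $(*)$, so the edges form a ladder by (C1).

Let $i$ be tight. By Lemma 9(b), $G_i$ is proper, and there is a functional $h$ on $U(i,\beta_i)$ that vanishes on $Z_i(\beta_i)$ and has $h(\hat\alpha_i)=1$ and $h(\hat\beta_i)=\kappa<0$. By $(*)$, we can extend $h$ to $\mathbb R^{d+1}$ so that it vanishes on all vectors attached to later events.

The vectors attached to earlier events, other than $\hat\alpha_i$, lie in $Z_i(\beta_i)$. Thus $h$ vanishes on every edge $E_l$. It also vanishes on every earlier tight face $G_l$, since $\operatorname{lin}G_l\subset Z_i(\beta_i)$. It takes both signs on $G_i$.

We have found a ladder of length $|I|$. This proves Proposition 7, and with it Theorems 6 and 1. ∎

## 5. Proof of Theorem 2

The bounds on $\tau(P)$ are in Lemma 5.

### The bound $O(n^{d-1})$

We charge each vertex to a vertex with fewer nearest sites. The charging walk is modelled on the shadow-vertex rule of linear programming.

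*Unbounded edges.* Choose a finite set $Y$ of nonzero vectors such that every $z$ with $\|z\|=1$ satisfies $\|y+z\|<1/2$ for some $y\in Y$. This property survives small perturbations of $Y$. Add the sites $RY$ to $X$, keeping the set generic, with $R$ so large that all old vertices persist.

If $c=-\rho z$ with $\|z\|=1$ and $\rho\ge R$, then $\|Ry-c\|\le\rho-R/2$ for some $y\in Y$. Each old site $x$ has $\|x-c\|\ge\rho-\|{-x}\|$. So for large $R$, only new sites are nearest to distant points. We may therefore assume that the diagram has $O(1)$ unbounded edges.

Let $v_s$ be the number of vertices with exactly $s$ nearest sites. Clearly $v_s=O(n^s)$. By Lemma 4 it suffices to show that
$$v_s=O(v_{s-1}+1)\qquad\text{for } s\in\{d,d+1\}.\tag{6}$$

*One step.* Consider a vertex with $s\in\{d,d+1\}$ nearest sites, and let $f$ be the ball centred there that touches them. By genericity, its contacts form a set $B\subset A$ whose lifts are a basis of $\mathbb R^{d+1}$.

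* If $s=d+1$, every nearest site has one contact. Put $Z=0$.
* If $s=d$, the contacts of one site are the ends of an edge $E$ of $Q$, and every other nearest site has one contact. Put $Z=\operatorname{lin}E$.

In both cases some nonzero functional $h$ vanishes on $Z$ and is nonnegative on $Q$. Call $a\in B$ *free* if it is the only contact of its site. The free contacts generate a full-dimensional simplicial cone $\Gamma(B)$ in $\mathbb R^{d+1}/Z$, which lies in the half-space $h\ge0$.

For free $a$, let $b_a$ be the affine function equal to $1$ at $a$ and $0$ on $B\setminus\{a\}$. As $\lambda$ increases from $0$, the ball $f-\lambda b_a$ releases the site of $a$ and keeps all other contacts. Its centre follows an edge of the diagram.

If this edge is bounded, it ends at a point with a larger label. That point is a vertex, either by genericity or because it is a site. It has $s-1$ or $s$ nearest sites. In the latter case a new site has arrived with a single contact $a'$. We then have $b_a(a')<0$, since that site was outside the ball just before. Thus $Z$ is unchanged, and $B$ becomes $B'=(B\setminus\{a\})\cup\{a'\}$. The cones $\Gamma(B)$ and $\Gamma(B')$ lie on opposite sides of their common facet.

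*The walk.* Choose a segment in $\mathbb R^{d+1}/Z$ from the interior of the initial cone to a point where $h<0$. Choose it to avoid all subspaces of codimension at least $2$ spanned by images of vectors $\hat a$, $a\in A$.

The segment leaves the current cone through the relative interior of one facet. Release the free contact opposite that facet. If we again reach a vertex with $s$ nearest sites, the segment enters the interior of the new cone, and we repeat.

The exit points advance strictly along the segment, so no set $B$ occurs twice. Within $\binom m{d+1}$ steps we therefore reach an unbounded edge or a vertex with $s-1$ nearest sites. Vertices have bounded degree, by the proof of Lemma 4. So each destination is reached from $O(1)$ starting vertices, which proves (6).

### Sharpness

By Theorem 1, it suffices to find a centrally symmetric $Q$ with a ladder of length $d-1$. For $d\le3$, Lemma 5 provides one.

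For $d\ge4$, take a centrally symmetric polytope $Q_0\subset\mathbb R^3$ with two skew edges $E_1,E_2$, and with $2(d-3)$ distinct vertices $\pm w_1,\dots,\pm w_{d-3}$ not on these edges. A prism over a regular polygon with a large even number of sides will do. In $\mathbb R^3\times\mathbb R^{d-3}$, let $Q$ be the convex hull of $Q_0\times\{0\}$ and all points $(\pm w_j,\pm e_j)$, with independent signs.

The polytope $Q$ projects onto $Q_0$, and preimages of faces are faces. Hence
$$E_1\times\{0\},\quad E_2\times\{0\},\quad \{w_j\}\times[-e_j,e_j]\quad(1\le j\le d-3)$$
are edges of $Q$. They form a ladder: use (C1) for the first two, and the $j$-th new coordinate for the edge over $w_j$. ∎

## 6. The $\ell_1$ metric: proof of Theorem 3

Here $Q$ is a cube. Ladders are affinely invariant, so we work in $[0,1]^d$.

Long ladders in the cube turn out to be governed by the coin-weighing problem. Our upper bound uses the entropy form of the Erdős–Rényi bound [9]. Our construction adapts the doubling idea behind the detecting matrices of Cantor and Mills [5]; see also Lindström [13].

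### 6.1 The bound $\tau_d\ge\lfloor(2d+1)/3\rfloor$

In the following faces, all unmentioned coordinates are $0$. Start with the edge $[0,e_1]$. For each successive block of three unused coordinates $(x,y,z)$, append two faces:

1. the edge $\{0\le x\le1,\ y=z=1\}$, crossed by $x-y/2$;
2. the square $\{0\le y,z\le1\}$, crossed by $y-z$.

Each of these functions vanishes on all earlier faces. If two coordinates $(x,y)$ remain, append the edge $\{0\le x\le1,\ y=1\}$, crossed by $x-y/2$. The resulting ladder has length $\lfloor(2d+1)/3\rfloor$.

With Lemma 5, this gives $\tau_4=3$.

### 6.2 The upper bound

Let $G_1,\dots,G_t$ be a ladder. Call step $i$ *small* if $\dim W_i=\dim W_{i-1}+1$, and *big* otherwise. If there are $q$ big steps, then $t+q\le d+1$.

Let $F_i$ be the set of coordinates that vary on $G_i$, and let $\Phi_i=F_1\cup\dots\cup F_i$. For each big step $b$, choose a vertex $v_b$ of $G_b$.

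For small $i$, the kernel of $u_i$ in $W_i$ is $W_{i-1}$. Since $u_i$ takes both signs on $G_i$, there is a relative interior point $p_i$ of $G_i$ with $\hat p_i\in W_{i-1}$. By induction, for every $i$,
$$W_i=\operatorname{span}\{\hat v_b:b\le i\text{ big}\}+\operatorname{span}\{(e_k,0):k\in\Phi_i\}.\tag{7}$$
The function $u_i$ is not constant on $G_i$, and it does not depend on the coordinates in $\Phi_{i-1}$. So we can choose $k_i\in F_i\setminus\Phi_{i-1}$.

For small $i$, let $y_i\in\{0,1\}^q$ list the $k_i$-th coordinates of all the $v_b$. Expand $\hat p_i\in W_{i-1}$ according to (7). Let $\lambda_i\in\mathbb R^q$ list the coefficients of the $\hat v_b$, with zeros for $b>i$. These coefficients sum to $1$.

For small $l\ge i$ we have $k_l\notin\Phi_{i-1}$, so $\langle\lambda_i,y_l\rangle$ is the $k_l$-th coordinate of $p_i$. Also $k_i\in F_i$, while $k_l\notin F_i$ for $l>i$. Hence
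$$\langle\lambda_i,y_i\rangle\in(0,1),\qquad\langle\lambda_i,y_l\rangle\in\{0,1\}\quad\text{for small } l>i.\tag{8}$$

It follows that the $N=t-q$ vectors $y_i$ have distinct subset sums. Otherwise there is a nontrivial relation $\sum\varepsilon_ly_l=0$ with $\varepsilon_l\in\{0,\pm1\}$. Apply $\lambda_i$ for the first $i$ with $\varepsilon_i\ne0$. By (8) the result is not an integer, a contradiction.

The sum of a uniformly random subset therefore has entropy $N$ bits. Each of its $q$ coordinates is binomial with at most $d$ fair trials, and so has entropy at most $\frac12\log_2d+O(1)$. By subadditivity,
$$N\le q\left(\tfrac12\log_2d+O(1)\right).$$
Put $c=d+1-t\ge q$. Then $d+1=c+q+N\le c(\frac12\log_2d+O(1))$, and hence
$$\tau_d\le d-(2-o(1))\,d/\log_2d .$$

*The case $d=5$.* Suppose $t=4$. By Lemma 5, steps 1 and 2 are big, so steps 3 and 4 are small. Write $\lambda_3=(\lambda,1-\lambda)$. By (8), we get $0<\lambda<1$, and then $y_4\in\{(0,0),(1,1)\}$. But then $\langle\lambda_4,y_4\rangle\in\{0,1\}$, contradicting (8). Together with Section 6.1, this gives $\tau_5=3$.

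### 6.3 The matching construction

A *$(q,N)$-system* consists of vectors $y_1,\dots,y_N\in\{0,1\}^q$ and linear functionals $\lambda_1,\dots,\lambda_N$ on $\mathbb R^q$ such that
$$\lambda_i(y_i)=\tfrac12,\qquad\lambda_i(y_l)\in\{0,1\}\quad\text{for }l>i.$$
Subsequences of systems are systems. Direct sums of systems are systems, with both parameters added.

**Lemma 10.** If a $(q,N)$-system exists and $d=N+q+1\ge2$, then $\tau_d\ge d-q$.

*Proof.* Use coordinates $(x_1,\dots,x_N,z_0,\dots,z_q)$. Let $v_0=0$. For $1\le b\le q$, let $v_b$ be the vertex with $z=0$ and $x_l=(y_l)_b$ for all $l$. Consider the edges $E_0,\dots,E_q,E'_1,\dots,E'_N$ in this order, where:

* $E_b$ starts at $v_b$ and runs in direction $z_b$;
* $E'_i$ has $x_i$ free, $z=0$, $x_l=0$ for $l<i$, and $x_l=\lambda_i(y_l)$ for $l>i$.

The affine hull of the edges before $E_i'$ contains $0$, so it is a linear subspace. It contains all the $v_b$ and the directions $x_l$ for $l<i$. The point $\sum_{b\ge1}\lambda_i(e_b)v_b$ has $z=0$ and $x_l=\lambda_i(y_l)$ for all $l$. It differs from the midpoint of $E_i'$ only in those directions. So this hull contains the midpoint of $E'_i$.

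Follow the dimension of the span of the lifted edges, which ends at $d+1$. Each $E'_i$ raises it by at most $1$, and can be crossed by (C2) when it does raise it. Each $E_b$ raises it by at most $2$, and can be crossed by (C1) when it raises it by $2$. The edges that can be crossed therefore form a ladder of length at least $(d+1)-(q+1)$. ∎

**Lemma 11.** A $(q,N)$-system yields a $(2q+1,\,2N+q)$-system.

*Proof.* Let $\mathbf 1$ be the all-ones vector. In $\mathbb R^q\times\mathbb R^q\times\mathbb R$, list these three groups of vectors in order:
$$(e_j,0,0)\ \ (j\le q),\qquad(y_i,y_i,0)\ \ (i\le N),\qquad(y_i,\mathbf 1-y_i,1)\ \ (i\le N).$$
Define linear maps
$$S(x,x',z)=\tfrac12(x+x'-z\mathbf 1),\qquad T(x,x',z)=\tfrac12(x-x'+z\mathbf 1).$$
The map $S$ sends the three groups to $e_j/2$, $y_i$ and $0$, respectively. The map $T$ sends the third group to $y_i$. As functionals, use the $j$-th coordinate of $S$ for the first group, $\lambda_i\circ S$ for the second, and $\lambda_i\circ T$ for the third. ∎

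Starting from the empty $(1,0)$-system, Lemma 11 gives systems with
$$q_k=2^k-1,\qquad N_k=(k-2)2^{k-1}+1\qquad(k\ge1).$$
For large $d$, let $k=\lfloor\log_2(d/\log_2^2d)\rfloor$, and take the direct sum of $\lceil d/N_k\rceil$ copies. It has at least $d$ vectors, in dimension
$$q\le\frac{2d}{k-2}+2^k=(2+o(1))\frac d{\log_2d}.$$
Keep $d-q-1$ of the vectors and apply Lemma 10. This gives $\tau_d\ge d-(2+o(1))\,d/\log_2d$, and completes the proof of Theorem 3. ∎

## 7. What remains open

Theorem 1 determines the exponent for every $P$, but leaves a polylogarithmic gap. The gap is closed when $\tau(P)=d-1$, by Theorem 2, and when $P$ is a cube or a simplex, by [4]. I do not know whether $V_P(n)=\Theta(n^{\tau(P)})$ always holds. I also do not know a closed formula for $\tau_d$.

## References

1. Á. J. Alonso, M. Kerber, T. Lam, M. Lesnick, A. Rathod. Bifunction and interlevel Delaunay trifiltrations. arXiv:2605.21636, 2026.
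2. B. Aronov. A lower bound on Voronoi diagram complexity. *Inform. Process. Lett.* 83, 2002.
3. B. Aronov, O. Cheong, M. G. Dobbins, X. Goaoc. The number of holes in the union of translates of a convex set in three dimensions. arXiv:1502.01779.
4. J.-D. Boissonnat, M. Sharir, B. Tagansky, M. Yvinec. Voronoi diagrams in higher dimensions under certain polyhedral distance functions. *Discrete Comput. Geom.* 19, 1998.
5. D. G. Cantor, W. H. Mills. Determination of a subset from certain combinatorial properties. *Canad. J. Math.* 18, 1966.
6. L. P. Chew, R. L. Drysdale. Voronoi diagrams based on convex distance functions. *Proc. SoCG*, 1985.
7. F. Criado, M. Joswig, F. Santos. Tropical bisectors and Voronoi diagrams. arXiv:1906.10950.
8. H. Edelsbrunner. The upper envelope of piecewise linear functions: tight bounds on the number of faces. *Discrete Comput. Geom.* 4, 1989.
9. P. Erdős, A. Rényi. On two problems of information theory. *Publ. Math. Inst. Hungar. Acad. Sci.* 8, 1963.
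10. M. Glisse. Lower bound on the Voronoi diagram of lines in $\mathbb R^d$. arXiv:2103.17251.
11. C. Icking, L. Ma. A tight bound for the complexity of Voronoi diagrams under polyhedral convex distance functions in 3D. *Proc. STOC*, 2001.
12. V. Klee. On the complexity of $d$-dimensional Voronoi diagrams. *Arch. Math.* 34, 1980.
13. B. Lindström. On a combinatorial problem in number theory. *Canad. Math. Bull.* 8, 1965.
14. E. Papadopoulou, M. Suderland, Z. Wang. A collapse process for farthest Voronoi diagrams of lines in three dimensions. arXiv:2609.29865, 2026.
15. M. Sharir. Almost tight upper bounds for lower envelopes in higher dimensions. *Discrete Comput. Geom.* 12, 1994.
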